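\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\les}{\lesssim}
\newcommand{\mc}{\mathcal}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sn}[1]{[\![#1]\!]}

\begin{document}

\title[Stability of line solitary water-waves]{Nonlinear transverse stability of solitary waves\\ for the gravity water-waves system}
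\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the small line solitary waves of the three-dimensional gravity water-waves system in finite depth are asymptotically stable. Every sufficiently small, smooth and localized perturbation gives a global solution, which converges uniformly, at the rate $t^{-1/2}$, to a solitary wave with a displaced crest. No a priori bound on the solution is assumed.
\end{abstract}
\maketitle

\section{Introduction}

We study a layer of perfect fluid in potential motion under gravity, without surface tension. Gravity and the depth at rest are normalized to one, and the fluid fills
$$\Omega_t=\{(X,z)\in\R^3:\ -1<z<\eta(t,X)\},\qquad X=(x,y).$$
The velocity potential $\Phi$ is harmonic and $\p_z\Phi=0$ at the bottom, so $\Phi$ is determined by its trace $\psi$ on the surface. With the Dirichlet-Neumann operator $G[\eta]\psi=(\p_z\Phi-\na\eta\cdot\na_X\Phi)|_{z=\eta}$, the motion is governed by
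\begin{equation}\label{ww}
\p_t\eta=G[\eta]\psi,\qquad
\p_t\psi=-\eta-\frac12|\na\psi|^2+\frac{(G[\eta]\psi+\na\eta\cdot\na\psi)^2}{2(1+|\na\eta|^2)} .
\end{equation}
We abbreviate this as $\p_tU=\mc F(U)$, $U=(\eta,\psi)$. The system has line solitary waves.

\begin{theo}[Friedrichs-Hyers \cite{FH}, Beale \cite{Be}; see also \cite{PS}]\label{exist}
There is $d>0$ such that, for $\ep>0$ small and $c=(1-\ep^2)^{-1/2}$, the system \eqref{ww} has a nontrivial solution $Q_c(x-ct)$, $Q_c=(\eta_c,\psi_c)$, with $\psi_c(+\infty)=0$ and
$$|\p_x^j(\eta_c,\psi_c')|\le C_j\,\ep^2e^{-d\ep|x|},\qquad j\ge0 .$$
The profile $(\eta_c,\psi_c')$ is smooth in $c$, and its derivatives in $c$ decay at the same exponential rate.
\end{theo}

Our aim is to solve the Cauchy problem globally near these waves. Ming, Rousset and Tzvetkov \cite{MRT} constructed, with strong surface tension, solutions on $[0,\infty)$ which converge to one or several solitary waves. Their solutions are prescribed at $t=+\infty$, and they explain the obstacle to a theory for general data. The global existence theorems, such as \cite{GMS,Wu}, concern regimes without solitary waves, while the local theory needs much more regularity than the Hamiltonian controls. This is why the stability theorems of Mielke \cite{Mi} and Buffoni \cite{Bu} assume that the solution exists and stays regular. The later global results \cite{Wa,IPT} are set near the state of rest.

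With strong surface tension, line solitary waves are transversely unstable \cite{RT,SZ}. Without surface tension they are expected to be stable. Their linear stability was proved by Pego and Sun \cite{PS} for perturbations independent of $y$, and by Rousset and Sun \cite{RS} for transverse perturbations. Nonlinear stability is known for semilinear models which are globally well-posed in the energy space, the KP-II and Benney-Luke equations \cite{Miz,MS}. For \eqref{ww} it is left open in \cite{RS}. Our main result settles this question. We write $u=(\eta,\na\psi)$ and $u_c=(\eta_c,\psi_c',0)$.

\begin{theo}\label{main}
There are an integer $s$ and $\ep^*>0$ such that, for every $\ep\in(0,\ep^*]$, there are $\de_0,C>0$ with the following property. If
$$\de:=\|e^{\ep\jp X}(U_0-Q_c)\|_{H^{s+1}(\R^2)}\le\de_0,$$
then the solution of \eqref{ww} with initial datum $U_0$ exists for all $t\ge0$, and $u(t)-u_c(x-ct)\in L^\infty_{loc}([0,\infty);H^{s-1})$. Moreover there is a function $\ga(t,y)$ such that, for all $t\geq0$,
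$$\|\ga(t)\|_{L^\infty}\le C\de,\qquad
\|\na_{t,y}\ga(t)\|_{L^\infty}+\big\|u(t)-u_c(x-ct-\ga(t,y))\big\|_{W^{s/2,\infty}(\R^2)}\le \frac{C\de}{(1+t)^{1/2}} .$$
In particular $\|u(t)-u_c(x-ct)\|_{L^\infty}\le C\de$ for all $t\ge0$.
\end{theo}

To our knowledge, this is the first nonlinear stability theorem for a solitary water wave which is not conditional on the existence of the solution. No symmetry or moment condition is imposed on the perturbation. The theorem does not cover perturbations independent of $y$, for which global existence remains open.

The proof has three steps. Near the wave we use the exponential weights of Pego and Weinstein \cite{PW} and the linear theorem of \cite{RS}. As Mizumachi found for KP-II \cite{Miz}, the local speed and direction of the crest behave like solutions of viscous conservation laws. We treat them with a change of coordinates and a damping estimate, in the spirit of \cite{JNRZ}.

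The modulated crest leaves long waves behind it. Heuristically, those emitted near time $t$ have height $t^{-1}$, width $t^{1/2}$ and length $t$. This is exactly the scaling of KP-II (see \cite{HHK}), so their self-interaction is critical, and they are not localized enough for \cite{Wa}. The second step turns their source into an initial datum, by adding a linear wave ahead of the solitary wave.

The third step is a global estimate for such critical data. We combine a modified energy, as in \cite{AD,HIT}, with a normal form \cite{Sh} and time-weighted Lebesgue norms, as in \cite{CW}. The main point is a norm built on angular sectors, in which the estimates close without logarithmic loss.

Section \ref{prel} gathers the tools and states the bootstrap assumptions. Section \ref{near} contains the first step and Section \ref{error} the second. The third occupies Sections \ref{energy} and \ref{decay}, and we conclude in Section \ref{end}.

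\smallskip\noindent\emph{Conventions.} From now on we work in the frame moving at speed $c$, and the initial time is $t=1$. The letter $r$ denotes a number of lost derivatives. It is increased finitely many times and does not depend on $s$. We take for $s\gg r$ a multiple of $16$, and set
$$m=3s/4,\qquad m'=13s/16,\qquad n=7s/8 .$$
We choose $s$, then $\ep$, then $\de$. We put $a=\hat a\ep$, where $\hat a\le\min(d/10,1/4)$ is a small absolute constant. Unless otherwise stated, implicit constants may depend on $s$ and $\ep$. Finally $\|\cdot\|_q$ is the $L^q$ norm and $\La=(|D|\tanh|D|)^{1/2}$.

\section{Preliminaries for the proof of Theorem \ref{main}}\label{prel}

\subsection{The Dirichlet-Neumann operator}
We shall let the equation act on pairs $u=(\eta,v)$ where $v$ is not a gradient. Let $\phi$ solve $\Delta\phi=-\dv v$ in the fluid, with $\phi=0$ on the surface and $\p_z\phi=0$ at the bottom. Set $K[\eta]v=\int_{-1}^\eta(v+\na_X\phi)\,dz$, so that $G[\eta]=-\dv K[\eta]\na$. We use the quantities
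$$B=\frac{\na\eta\cdot v-\dv K[\eta]v}{1+|\na\eta|^2},\quad V=v-B\na\eta,\quad D_t=\p_t-c\p_x+V\cdot\na,\quad \mathfrak a=1+D_tB .$$
The equation makes $\mathfrak a$ a function of $u$. We recall the shape derivative formula \cite{La}
\begin{equation}\label{shape}
dG[\eta](f)\psi=-G[\eta](fB)-\dv(fV).
\end{equation}

Let $A[u]$ be operators depending on $u$ in a small ball of $W^{l,\infty}$, covariantly under translations. We call $A$ a \emph{family of order $\mu$} if the following holds. For all real functions $\rho_0,\dots,\rho_j$ with bounded derivatives and $\sum\|\na\rho_i\|_\infty\le1/2$, the operator
\begin{equation}\label{family}
e^{\rho_0+\dots+\rho_j}\,d^jA[u](e^{-\rho_1}f_1,\dots,e^{-\rho_j}f_j)\,e^{-\rho_0}
\end{equation}
is pseudodifferential of order $\mu$, with seminorms $\les\prod\|f_i\|_{W^{l,\infty}}$. Only a fixed number of seminorms is used. Orders add under composition. The difference $e^\rho Ae^{-\rho}-A=\int_0^1[\rho,e^{\tau\rho}Ae^{-\tau\rho}]d\tau$ has order $\mu-1$, so commutators of scalar families gain one order.

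\begin{lem}\label{DN}
$K[\eta]$ and $G[\eta]$ are families of order $0$ and $1$, with $l=r$. The same holds, as functions of $(\eta,p)$, when $\na$ is replaced by $\na^p=(\p_x,\p_y-p\p_x)$.
\end{lem}

The proof is in the appendix. A function $\Phi(u)$ is \emph{quasi-local} if multiplication by $\Phi(u)$ is a family of order $0$ with $l=r$. This is the case for $B$, $V$, $\mathfrak a$ and $\mc F$. Taking $\rho_i=-\nu\jp{\cdot-X}$ with $\nu=1/(10s)$ in \eqref{family}, we get for $j\le2s$
\begin{equation}\label{local}
|d^j\Phi(u)(f_1,\dots,f_j)|\les\prod_i\mc Mf_i,\qquad
\mc Mf(X)=\sup_{X'}e^{-\nu|X-X'|}\sum_{|\al|\le r}|\p^\al f(X')| .
\end{equation}
With a loss of $r$ derivatives, $\mc M$ is bounded in all the Lebesgue, mixed and weighted norms used below, since $\ep\ll\nu$. Derivatives of $\Phi(u)$ are estimated by the chain rule and \eqref{local}. In each term, at most one factor carries more than half of the derivatives.

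The system now reads
\begin{equation}\label{wwu}
\p_tu=\mc Au+\mc D\mc N(u),\qquad \mc Au=c\p_xu-(\dv K[0]v,\na\eta),\qquad \mc D(f,f')=(\dv f,\na f'),
\end{equation}
where $\mc N$ is quasi-local and vanishes to second order.

We shall also freeze coefficients. Let $\Phi(b)$ be a quasi-local expression in a function $b(y)$ and in profiles depending smoothly on $(x,b(y))$. Assume that $\Phi(b)=0$ for constant $b$. To evaluate it at a point $(x,y)$, apply Taylor's formula at the constant $b(y)$. This gives
\begin{equation}\label{freeze}
\Phi(b)=\Phi_1(x,b)\,\p_yb+O\big(\mc M\p_y^2b+(\mc M\p_yb)^2\big),
\end{equation}
after halving $\nu$. For $\Phi(b)-d\Phi(0)b$ the coefficient is $\Phi_1(x,b)-\Phi_1(x,0)$, and the first error term has an additional factor $\mc Mb$. If $\Phi$ vanishes with the profiles, all terms inherit their decay in $x$.

\subsection{Linear stability properties of the solitary wave}
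Let $\mc L=c\p_x+d\mc F(Q_c)$ and $\mc L(k)=e^{-iky}\mc Le^{iky}$, which is even in $k$. With $B_c=B(u_c)$, set
$$\|w\|_{X^l}=\|e^{ax}w_1\|_{H^l}+\|e^{ax}(w_2-B_cw_1)\|_{H^{l+1/2}} .$$

\begin{prop}[Rousset-Sun {\cite[Theorems 1.2, 1.4, Corollary 1.5]{RS}}]\label{RS}
For $\ep$ small there are $k_0,\be>0$ and, for $|k|\le k_0$, spectral projections $P(k)$ of $\mc L(k)$ in the weighted space, of rank two and smooth in $k$, with the following properties.
\begin{enumerate}
\item The eigenvalues on the range of $P(k)$ are $\la(\pm k)$, where $\la$ is smooth,
$\la(k)=i\la_1k-\la_2k^2+O(k^3)$ with $\la_1,\la_2>0$, and $\operatorname{Re}\la(k)<0$ for $k\ne0$.
\item $\|e^{t\mc L}(1-1_{|D_y|\le k_0}P(D_y))\|_{X^0\to X^0}\les e^{-\be t}$ for $t\geq0$.
\end{enumerate}
\end{prop}

Here $k_0/\ep^2$ is a small constant, and the sign of $\operatorname{Re}\la$ comes from the expansion, read in the KP-II variable $k/\ep^2$. This proposition is the only spectral information that we use.

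For $h=(\ga,\si)$ put $\mc Ih=-\ga\p_xQ_c+\si\p_cQ_c$. We have $\mc L(0)\mc I(\ga,\si)=\mc I(\si,0)$, so $\mc I$ parametrizes the range of $P(0)$. For $|k|\le k_1$ small, define $\Pi(k)$ by $P(k)=P(k)\mc I\Pi(k)$, and set $M(k)=\Pi(k)\mc L(k)\mc I$. These are smooth and even in $k$, and
\begin{equation}\label{M}
\Pi\mc I=1,\quad \Pi\mc L=M\Pi,\quad M(k)=\begin{pmatrix}O(k^2)&1+O(k^2)\\-\la_1^2k^2+O(k^4)&O(k^2)\end{pmatrix}.
\end{equation}
The lower left entry is found from $\det M=\la(k)\la(-k)$. We can write $\mc L(k)\mc I-\mc IM(k)=-k^2R(k)$ with $R$ smooth and $\Pi R=0$. Fix an even cut-off $0\le\chi\le1$, equal to $1$ near $0$ and supported in $(-k_1,k_1)$. Set
$$\mc L'=\mc L-\mc I(\chi\Pi)(D_y),\qquad \|f\|_{q,l}=\big\|\,\|e^{ax}f\|_{H^l(\R\times[j,j+1])}\big\|_{\ell^q(j\in\mathbb Z)} .$$

\begin{lem}\label{semi}
There is $\be'>0$ such that $\|e^{t\mc L'}f\|_{q,n}\les e^{-\be't}\|f\|_{q,n+1}$ for $1\le q\le\infty$.
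\end{lem}
\begin{proof}
For $|k|\le k_1$ we have $\Pi\mc L'=(M-\chi)\Pi$, and the spectrum of $M-\chi$ stays in a compact subset of $\{\operatorname{Re}\la<0\}$. Hence the component $P(k)$ of the solution decays exponentially. So does the other component, by Proposition \ref{RS} and Duhamel's formula. For $|k|\ge k_1$, Proposition \ref{RS} applies directly. This gives decay in $X^0$.

In the variables defining $X^l$, the operator $\mc L'$ equals $(c-V_1(u_c))\p_x$ plus an operator of order $1/2$. Thus $\|f\|_{X^n}\approx\sum_{i+j\le n}\|\mc L'^i\p_y^jf\|_{X^0}$, and the decay holds in $X^n$. The first two iterated commutators of $\mc L'$ with $y$ are bounded on $X^n$. By Duhamel's formula, those of $e^{t\mc L'}$ decay exponentially. So the norm of $e^{t\mc L'}$ between the strips $j$ and $j'$ is $O(e^{-\be't}\jp{j-j'}^{-2})$, and Schur's test concludes.
\end{proof}

We set $w_*=-\mc L'(0)^{-1}R(0)(1,0)^t$. Then $e^{ax}w_*\in H^\infty(\R)$ and $\Pi(0)w_*=0$.

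\subsection{Decomposition of the solution}
By \cite{ABZ}, \eqref{ww} is locally well-posed in the uniformly local class $\eta,\psi\in H^s_{ul}$, $V,B\in H^{s-1/2}_{ul}$, when $1+\eta$ and $\mathfrak a$ are bounded below by a positive constant. The solution continues as long as these norms and lower bounds are controlled. Let $U$ be this solution.

For $b=(\si,p)$ small, let
$$Q^b(x)=(\eta^b,\psi^b)(x)=Q_{(c+\si)/\jp p}(x/\jp p),\qquad u^b=(\eta^b,\p_x\psi^b,-p\,\p_x\psi^b).$$
For constant $b$, $Q^b(x-\si t-py)$ is an exact solution, by rotation invariance. We define $h=(\ga,\si)(t,y)$, $p=\p_y\ga$ and $w$ by
\begin{equation}\label{h}
U(t,x+\ga,y)=Q^{b(t,y)}(x)+w(t,x,y),\qquad \p_th=M(D_y)h+\pi,\qquad \pi=(\chi\Pi)(D_y)w,
\end{equation}
with $h(1)=0$. This is an ordinary differential equation in the space of $L^1(\R)$ functions with spectrum in $\operatorname{supp}\chi$. We also set
$$w'=w-\p_yp\;w_*,\qquad \tilde u=u^{b(t,y)}(x-\ga),\qquad u^R=u-\tilde u .$$
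Note that
\begin{equation}\label{uRw}
u^R(t,x+\ga,y)=(w_1,\na^pw_2)+(0,0,\p_yb\cdot\p_b\psi^b).
\end{equation}

We write $f=\mc O(A)$ if $f$ has norm $\les At^{-\frac12(1-\frac1q)}$ for $q=1$ and $q=\infty$, hence for all $q$. The norm is that of $L^q$ for functions of $y$, and $\|\cdot\|_{q,n}$ for functions of $X$. Let $\de_1=\de^{2/3}$. Until Section \ref{end} we assume that on some interval $[1,T]$, with constants equal to one,
\begin{gather}
\p_y^jb=\mc O(\de_1t^{-j/2})\quad(j=0,1,2),\qquad w'=\mc O(\de_1t^{-1}),\label{B1}\\
\|u^R\|_{W^{m,4}}+t^{25/48}\|u^R\|_{W^{m,8}}\le\de_1 .\label{B2}
\end{gather}
No constant below depends on $T$. Since $\Pi(0)w_*=0$, we have $\pi=\mc O(\de_1t^{-1})$. By \eqref{M}, for some constant $\mu_0$ and up to errors $\mc O(\de_1t^{-1})$,
\begin{equation}\label{mod}
\p_t\ga-\si=\mu_0\p_yp,\qquad \p_t\si=\la_1^2\p_yp,\qquad \p_tp=\p_y\si .
\end{equation}
In particular $\|\ga\|_\infty\le\|p\|_1\le\de_1$ and $\|\ga\|_2\les\de_1t$. Also $\|u\|_{W^{m-1,\infty}}\le C\ep^2$, with $C$ independent of $\ep$.

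\section{Estimates in the vicinity of the solitary wave}\label{near}

\subsection{Weighted energy estimate}
We use the good unknowns $\psi_\be=\p^\be\psi-B\p^\be\eta$, as in \cite{La}, and keep track of the structure of the remainders. To $f=\p^\be\eta$ ($|\be|\le s$) and $f=\p^\be\psi$ ($1\le|\be|\le s$) we attach the index $i(f)=s-|\be|$. To $f=\psi_\be$ ($|\be|=s-1,s$) we attach $i(f)=s-|\be|+\frac12$. Let $\mc T^j$ be the set of finite sums of terms $A[u]f$, where $A$ is a family of order $i(f)-j$ with $l=s/2+r$. Let $\mc R^j$ be the subset in which $A[u]=0$ for constant $u$.

\begin{lem}\label{quasi}
For $|\al|=s$ we have $D_t\p^\al\eta-G\psi_\al\in\mc R^0$ and $D_t\psi_\al+\mathfrak a\,\p^\al\eta\in\mc R^{1/2}$. For $|\be|=s-1$ we have $\p^\be V,\p^\be B\in\mc T^{1/2}$.
\end{lem}
\begin{proof}
Expand $\p^\al(G\psi)$ into the terms $d^jG(\p^{\al_1}\eta,\dots,\p^{\al_j}\eta)\p^{\al_0}\psi$. By \eqref{shape}, the two terms in which one factor takes all the derivatives add up to $G\psi_\al-\dv(V\p^\al\eta)$. Every other term is a family of order one applied to its most differentiated factor. This follows from Lemma \ref{DN} if that factor comes from $\psi$, and from \eqref{shape}, differentiated $j-1$ times, if it comes from $\eta$. The family vanishes for constant $u$, because a second factor is differentiated. Hence
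$$D_t\p^\al\eta-G\psi_\al\in\mc R^{s-|\al|},\qquad |\al|=s-1,\ s .$$
The same expansion shows that the derivatives of order at most $s-2$ of $\na\eta,\na\psi,G\psi,V,B$ lie in $\mc T^1$. For $|\be|=s-1$, apply $\p^\be$ to $V+B\na\eta=\na\psi$ and to $B-V\cdot\na\eta=G\psi$. Modulo $\mc T^1$ we find
$$\p^\be V_j+\p_j\eta\,\p^\be B=\psi_{\be+e_j},\qquad \p^\be B-\na\eta\cdot\p^\be V=G\psi_\be ,$$
which proves the last assertion.

One derivative of the second equation in \eqref{ww} gives $D_t\p_j\psi-BD_t\p_j\eta+\p_j\eta=0$. Apply $\p^\be$, with $\al=\be+e_j$. The terms with no derivative on $V,B$ give $D_t\psi_\al+\mathfrak a\p^\al\eta$. Those with one derivative are combinations of $\p_iV_l\,\psi_{\al-e_i+e_l}$ and $\p_iB\,D_t\p^{\al-e_i}\eta$. Those containing $\p^\be V$ or $\p^\be B$ have just been treated, and the others lie in $\mc T^1$. All these remainders contain a second differentiated factor, so they belong to $\mc R^{1/2}$.
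\end{proof}

A dot denotes the difference between a quantity and its value at $Q_c$; thus $\dot u=u-u_c$. Let $Y$ be the list of the $\jp D^{i(f)}\dot f$. For $|\al|=s$ set $W_\al=(\zeta_\al,\varphi_\al)=(\p^\al\dot\eta,\dot\psi_\al)$. Subtracting the equations for $Q_c$ gives
\begin{equation}\label{W}
D_tW_\al=J\mc HW_\al+\operatorname{diag}(1,\jp D^{-1/2})A_\al[u]Y+\ell_\al,\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \mc H=\begin{pmatrix}\mathfrak a&0\\0&G\end{pmatrix}.
\end{equation}
Here $A_\al$ has order $0$ and vanishes for constant $u$. The term $\ell_\al$ collects differences of operators applied to derivatives of $Q_c$. By \eqref{local},
$$|\ell_\al|+|\na\ell_\al|\le C\ep^2e^{-10a|x|}\sum_{|\be|\le s/2+r}\mc M\p^\be\dot u .$$
For a weight $\rho$ we set $E_\rho=\|e^\rho Y\|_2$ and $\mc E_\rho=\sum_\al(\mc He^\rho W_\al,e^\rho W_\al)$. Since $\mc H$ is close to $\operatorname{diag}(1,\La^2)$, interpolation gives $E_\rho^2\approx\mc E_\rho+\|e^\rho\dot u\|_2^2$.

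\begin{prop}\label{weighted}
We have $E_{\ep\jp X}(t)\les\de e^{Ct}$ and $E_{ax}(t)\les\de+\sup_{\tau\le t}\|e^{ax}\dot u(\tau)\|_2$.
\end{prop}
\begin{proof}
Write $W^\rho=e^\rho W$. From \eqref{W} and the symmetry of $\mc H$,
\begin{multline}\label{dE}
\frac{d\mc E_\rho}{dt}=2\sum_\al\big(\mc HW^\rho_\al,(D_t\rho)W^\rho_\al+e^\rho\ell_\al\big)
+2\sum_\al\big(\mathfrak a\zeta^\rho_\al,(e^\rho Ge^{-\rho}-G)\varphi^\rho_\al\big)\\+\big(A_\rho[u]e^\rho Y,e^\rho Y\big).
\end{multline}
The last term comes from the $A_\al$ and from $[D_t,\mc H]+(\dv V)\mc H$. So $A_\rho$ has order $0$ and vanishes for constant $u$. The computation is justified by Friedrichs mollifiers, with weights decaying at infinity which increase to $\rho$. The right-hand side is $O(E_\rho^2)$, and so is $\frac d{dt}\|e^\rho\dot u\|_2^2$. This gives the first bound.

For $\rho=ax$ we have $D_t\rho=-a(c-V_1)$. Therefore, with $C$ independent of $\ep$,
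$$\frac{d\mc E_\rho}{dt}\le-2ac\,\mc E_\rho+C\ep^2E_\rho^2+CaE_\rho\sum_\al\|\varphi^\rho_\al\|_2 .$$
By interpolation, $\|\varphi_\al^\rho\|_2\le(\kappa+C\ep^2)E_\rho+C_\kappa\|e^\rho\dot u\|_2$ for every $\kappa>0$. Since $\ep^2\ll a$, we obtain $\frac d{dt}\mc E_\rho\le-a\mc E_\rho+C\|e^\rho\dot u\|_2^2$.
\end{proof}

\subsection{The modulation equations}

\begin{prop}\label{modul}
The bounds \eqref{B1} and \eqref{mod} hold with $C\de$ in place of $\de_1$. Moreover $E_{ax}\les\de t$.
\end{prop}
\begin{proof}
\emph{Step 1. The nonlinear terms.} We have $\|e^{ax}\dot u\|_2\les\|(\ga,b)\|_2+\|w\|_{2,1}\les\de_1t$. Proposition \ref{weighted} then gives $\|(w,w')\|_{2,s}\les\de_1t$. We interpolate with \eqref{B1}; the interpolation parameter is $8r/s$. For $s$ large and $q\ge8/7$ this yields
\begin{equation}\label{interp}
t^{1/2}\|w\|_{q,n+r}+t\|w'\|_{q,n+r}\les\de_1t^{\frac1{100}-\frac12(1-\frac1q)} .
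\end{equation}
Let $\mc F(\cdot,p)$ be $\mc F$ with $\na^p$ in place of $\na$. The expression $\mc G(b)=(c+\si)\p_xQ^b+\mc F(Q^b,p)$ vanishes for constant $b$, and
$$\p_tw=\mc G(b)+(\p_t\ga-\si)\p_xQ^b-\p_tQ^b+(c+\p_t\ga)\p_xw+\mc F(Q^b+w,p)-\mc F(Q^b,p).$$
To first order $U-Q_c=\mc Ih+w$. So the linear part of the right-hand side is $\mc Lw+\mc L\mc Ih-\mc I\p_th$, and \eqref{h} gives
\begin{equation}\label{weq}
\p_tw=\mc L'w+R(D_y)\p_y^2h+F ,
\end{equation}
where $F$ is at least quadratic. In $F$ we use \eqref{freeze}, \eqref{mod} and $w=\p_yp\,w_*+w'$. The result is
\begin{equation}\label{F}
F=\sum_{i,j}b_i\,\p_yb_j\,F_{ij}(x)+F',\qquad F'=\mc O(\de_1^2t^{-1-\frac1{100}}),
\end{equation}
with fixed profiles $F_{ij}$, and with $n+1$ derivatives in the norm of $F'$.

To check the bound on $F'$, note that its terms are of two kinds. The first kind is controlled by one of
$$b^2\p_yb,\quad b\,\p_y^2b,\quad (\p_yb)^2,\quad bw',\quad b^2w,\quad w\,\p_yb .$$
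These terms are $\mc O(\de_1^2t^{-3/2+1/100})$; for $q=1$ one puts two factors in $L^2_y$. The second kind is quadratic in $(w_1,\na^pw_2)$. We put the weight on the more differentiated factor and use \eqref{uRw} for the other. What remains is a product $w\,u^R$. By \eqref{interp} and \eqref{B2}, its norm is $\les\de_1^2t^{-1+\frac1{100}-\frac{25}{48}}$ for $q=\infty$. For $q=1$ it is $\les\de_1^2t^{-\frac9{16}+\frac1{100}-\frac{25}{48}}$, by H\"older's inequality with exponents $8/7$ and $8$. This proves \eqref{F}. In particular $F=\mc O(\de t^{-1})$.

\emph{Step 2. The parameters.} Apply $\chi\Pi$ to \eqref{weq}. Since $\Pi R=0$, we get $\p_t\pi=(M-\chi)\pi+\chi\Pi F$, and hence $\pi=\mc O(\de t^{-1})$. Moreover
$$\p_t(h+\pi)=M(h+\pi)+(1-\chi)\pi+\chi\Pi F .$$
The products $\si\p_y\si$ and $p\p_yp$ are derivatives in $y$. By \eqref{mod}, $p\p_y\si=\frac12\p_t(p^2)$ and $\si\p_yp=\frac12\la_1^{-2}\p_t(\si^2)$ up to $\mc O(\de_1^2t^{-3/2})$. Thus $\chi\Pi F=\p_tf_1+\p_yf_2+\mc O(\de t^{-1-1/100})$, where $f_1,f_2$ are smooth Fourier multipliers applied to quadratic forms in $b$.

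Let $\tilde h=h+\pi-f_1$ and $\tilde b=(\tilde h_2,\p_y\tilde h_1)$. The second row of $M$ vanishes at $k=0$, so
$$\p_t\tilde b=\tilde M(D_y)\tilde b+\p_yf_3+f_4+f_5,\qquad \tilde M(k)=ik\begin{pmatrix}0&\la_1^2\\1&0\end{pmatrix}+O(k^2).$$
Here $\p_y^jf_3=\mc O(\de t^{-(1+j)/2})$ for $j\le2$, and $f_4=\mc O(\de t^{-1-1/100})$. The term $f_5=\mc O(\de t^{-1})$ has spectrum away from $0$, where the semigroup decays exponentially. The matrix $\tilde M(k)$ is smoothly diagonalizable, with eigenvalues $\la(\pm k)$. Hence, on our frequency range, the kernel of $\p_y^je^{t\tilde M}$ has $L^q$ norm $\les\jp t^{-j/2-(1-1/q)/2}$.

In Duhamel's formula on $[1,t/2]$, we put all the derivatives on the kernel and measure the sources in $L^1$. On $[t/2,t]$ we measure the kernel in $L^1$, and in the term $f_3$ we leave only one derivative on it. This gives $\p_y^j\tilde b=\mc O(\de t^{-j/2})$ for $j\le2$. The same bounds follow for $b$.

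\emph{Step 3. The remainder.} By \eqref{weq},
$$\p_tw'=\mc L'w'+F+\big[R(D_y)\p_y^2h+\mc L'(\p_yp\,w_*)\big]-\p_t\p_yp\;w_* .$$
By the choice of $w_*$, the bracket is a smooth multiplier applied to $\p_y^2b$. All the sources are therefore $\mc O(\de t^{-1})$, and Lemma \ref{semi} gives $w'=\mc O(\de t^{-1})$. The bound on $E_{ax}$ follows from Proposition \ref{weighted}.
\end{proof}

\section{Error produced by the modulated solitary wave}\label{error}

By \eqref{wwu} we have $\p_tu^R=\mc Au^R+\mc D\mc N(u^R)+S$, where
$$S=\big[-\p_t\tilde u+\mc A\tilde u+\mc D\mc N(\tilde u)\big]+\mc D\big[\mc N(\tilde u+u^R)-\mc N(\tilde u)-\mc N(u^R)\big].$$
Let $\mc O_{loc}$ be defined like $\mc O$, with the weight $e^{2a\jp x}$ and with $n-r$ derivatives. We expand both brackets in the coordinate $x-\ga$. To the first we apply \eqref{freeze} and \eqref{mod}. The second equals $d\mc N(\tilde u)u^R+O(\mc M\tilde u\,(\mc Mu^R)^2)$; there we insert \eqref{uRw} and freeze $b$. Each bracket then takes the form $\sum_j\p_yb_j\,f_j(x-\ga)+\mc O_{loc}(\de t^{-1})$, with fixed localized profiles $f_j$.

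For $t>T$ we extend $h$ by $\p_th=M(D_y)h$. This preserves \eqref{mod} and the bounds on $b$. We extend $S$ by keeping the first bracket and the leading term of the second. With $b_\pm=\si\pm\la_1p$, we obtain for all $t\ge1$
\begin{equation}\label{S}
S=S_0+\mc O_{loc}(\de t^{-1}),\qquad S_0=\sum_\pm\p_yb_\pm\,S_\pm(x-\ga),\qquad (\p_t\mp\la_1\p_y)b_\pm=\mc O(\de t^{-1}).
\end{equation}
Note that $\p_tS_0$ and $\p_yS_0$ are $\mc O_{loc}(\de t^{-1})$. We cancel $S$ with a linear wave located ahead of the solitary wave:
$$g(t)=\int_t^\infty e^{(t-\tau)\mc A}S(\tau)\,d\tau,\qquad u^\sharp=(\eta^\sharp,v^\sharp)=u^R+g .$$

\begin{prop}\label{ghost}
We have
\begin{equation}\label{g}
\|g\|_2\les\de t^{-1/4},\qquad \|\na g\|_{H^{n-r}}+\|e^{-ax}g\|_{H^{n-r}}\les\de t^{-3/4}.
\end{equation}
On $[1,T]$ the field $v^\sharp$ is a gradient, and $\p_tu^\sharp=\mc Au^\sharp+\mc D\mc N(u^\sharp)+\mc D\Theta$ with
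\begin{equation}\label{Theta}
\|\na\Theta\|_{W^{n-r,8/7}}\les\de^2t^{-9/8},\qquad \|\Theta\|_{W^{n-r,q}}\les\de^2t^{-3/2+1/q}\quad(1\le q\le2).
\end{equation}
\end{prop}
\begin{proof}
The symbol of $\mc A$ has the eigenvalues $i\omega$, where $\omega=c\xi_1-\iota\La(\xi)$ and $\iota\in\{0,\pm1\}$. Its spectral projections are $O(\jp\xi^{1/2})$. Since $\p_{\xi_1}\omega\ge c-1>0$, we may take $(\omega,\xi_2)$ as variables, and Plancherel's theorem gives
\begin{equation}\label{trace}
\Big\|\int e^{-i\tau\omega(D)}f(\tau)\,d\tau\Big\|_2\les\|f\|_{L^1_xL^2_{\tau,y}} .
\end{equation}
This bounds $g$, $\p_yg$, and the whole contribution of $S-S_0$. For $\p_xg$ we use $|\xi|\les|\omega|+|\xi_2|$. An integration by parts turns $\omega$ into $\p_\tau S_0$, with a boundary term $S_0(t)$ of size $\de t^{-3/4}$.

For the weighted bound we shift $\xi_1$ by $\pm ia$. A square root $\zeta$ of $\xi_1^2+\xi_2^2$ then satisfies $|\operatorname{Im}\zeta|\le a$. The function $\zeta(\tanh\zeta/\zeta)^{1/2}$ has derivative at most $1$ on $\R$, and bounded third derivative in a strip. So $|\operatorname{Im}\La|\le a+Ca^3<ca$ when $\hat a$ is small. The entries of $e^{-\tau(\mc A-c\p_x)}$ are built from $\cos\tau\La$, $\La^{-1}\sin\tau\La$ and $\La^{-2}(1-\cos\tau\La)$. Hence $e^{-\tau\mc A}$ decays exponentially with the weight $e^{-ax}$, with a loss of $r$ derivatives. This proves \eqref{g}.

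We have $\p_tg=\mc Ag-S$. Up to a gradient, the velocity component of $S$ is that of $-(\p_t-c\p_x)\tilde u$. So the curl of the velocity component of $g-\tilde u$ is a function of $(x+ct,y)$. It stays bounded in $e^{ax}L^2$ as $t\to\infty$, hence it vanishes. Thus $\curl v^\sharp=0$.

Finally $\Theta=\mc N(u^R)-\mc N(u^\sharp)=-\mc N(g)+O(\mc Mu^R\,\mc Mg)$. We distribute the weights $e^{\pm ax}$ in the last product, which is then $O(\de^2t^{-3/2})$ in every $L^q$. For $\mc N(g)$ we use $|\na\mc N(g)|\les\mc Mg\,\mc M\na g$ and the consequence of \eqref{g}
\begin{equation}\label{gq}
\|g\|_{W^{n-r,q}}\les\de t^{-3/4+1/q},\qquad 2\le q\le8 .
\end{equation}
This gives \eqref{Theta}.
\end{proof}

From now on $\omega=c\xi_1-\La(\xi)$. Write $v^\sharp=\na\psi^\sharp$, and set
$$Z=\eta^\sharp+i\La\psi^\sharp=e(D)u^\sharp,\qquad Z'=\p_tZ-i\omega(D)Z=e(D)\mc D\mc N(u^R).$$
One passes between $u^\sharp$ and $(Z,\bar Z)$ by Mikhlin multipliers, losing at most half a derivative. From \eqref{B2} and \eqref{gq},
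\begin{equation}\label{Z8}
\|u^\sharp\|_{W^{m,8}}\les\de_1t^{-25/48},\qquad \|Z'\|_{W^{m-r,8}}\les\de_1^2t^{-25/24},\qquad \|Z'\|_{H^1}\les\de_1^2 .
\end{equation}
The last bound gives $\|u^\sharp\|_2\les\de t$, and therefore $\|\dot u\|_2\les\de t$.

\section{Higher-order energy estimate}\label{energy}

A polynomial bound is enough, provided that its exponent does not depend on $s$.

\begin{prop}\label{high}
On $[1,T]$ we have $E_0+\|Z\|_{H^{n-r}}\les\de t^{11}$.
\end{prop}
\begin{proof}
Call \emph{negligible} any quantity bounded by a multiple of
$$t^{-25/24}E_0^2+E_0E_{ax}+\|\dot u\|_2^{1/10}E_0^{19/10}.$$
The difference $u-u^\sharp=\tilde u-g$ is bounded in $e^{ax}W^{m,\infty}$. By \eqref{family}, every family $A$ of order $0$ thus satisfies
\begin{equation}\label{swap}
\|(A[u]-A[u^\sharp])Y\|_2\les E_{ax}.
\end{equation}

\emph{Step 1. The cubic terms.} By \eqref{dE}, \eqref{swap} and \eqref{Z8}, $\frac d{dt}\mc E_0$ equals $(dA_0[0](u^\sharp)Y,Y)$ up to negligible terms. Let $Z_\al^\pm=\zeta_\al\pm i\La\varphi_\al$, $Z^+=Z$ and $Z^-=\bar Z$. Up to an error $O(t^{-25/48}E_0+E_{ax}+\|\dot u\|_2)$ in $L^2$, $Y$ is obtained from the $Z^\pm_\al$ by multipliers of order $0$ supported in $|\xi|\ge1$. We are left with a sum of terms
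\begin{equation}\label{cubic}
\iint\kappa(\xi',\xi)\,\widehat{Z^{\iota_0}}(\xi')\,\widehat{Z_\al^{\iota_1}}(\xi)\,\overline{\widehat{Z^{\iota_2}_{\al'}}(\xi+\xi')}\,d\xi\,d\xi' .
\end{equation}
Apply \eqref{family} to the functions $X^\be e^{i\xi'\cdot X}$. It shows that the symbol of $dA_0[0]$ is smooth in $\xi'$, of order $0$ in $\xi$, and $O(\jp{\xi'}^{s/2+r})$. It vanishes at $\xi'=0$, because $A_0$ vanishes on constants. So $\kappa/|\xi'|$ satisfies Mikhlin bounds in $\xi'$, with the same growth.

Consider first the region $|\xi|\les\jp{\xi'}\approx N$, with $N\geq1$ dyadic. It contributes at most $t^{-25/48}N^{-s/5}E_0\sum_\al\|P_{\les N}Z^+_\al\|_2$. The last norm is bounded both by $E_0$ and by
$$N^{s+1}\|\dot u\|_2+N^{1/2}(t^{-25/48}E_0+E_{ax}).$$
Since $\min(E_0,N^{s+1}\|\dot u\|_2)\le N^{(s+1)/10}\|\dot u\|_2^{1/10}E_0^{9/10}$, the sum over $N$ is negligible.

\emph{Step 2. The correction.} In the region $|\xi|\gg\jp{\xi'}$, the phase of \eqref{cubic} is
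$$\Phi=\iota_0\La(\xi')+\iota_1\La(\xi)-\iota_2\La(\xi+\xi').$$
If $\iota_1=\iota_2$, then $|\Phi|\approx\La(\xi')$, because $|\na\La(\xi)|\les|\xi|^{-1/2}$. Otherwise $|\Phi|\approx|\xi|^{1/2}$. Let $\mc E'$ be the real part of the sum of the terms \eqref{cubic}, cut off to this region, with $\kappa$ replaced by $\kappa/(i\Phi)$. It is a sum of forms $(\mathfrak bZ_\al^{\iota_1},Z_{\al'}^{\iota_2})$. Here $\mathfrak b$ is pseudodifferential and linear in $Z$, with seminorms $\les\|Z\|_{W^{s/2+r,8}}$. Its order is $0$ if $\iota_1=\iota_2$, and $-1/2$ otherwise.

Modulo forms of order $-1/2$ in $Y$, $\mc E'$ is therefore a sum of terms
$$(\mathfrak b\,\mc H[0]W_\al,W_{\al'})+(\mathfrak b'JW_\al,W_{\al'}),$$
with scalar operators $\mathfrak b$ and $\mathfrak b'$ of orders $0$ and $1/2$. We define $\mc E''$ by replacing $\mc H[0]$ with $\mc H[u]$ in these terms. Clearly $|\mc E''|\les\de_1E_0^2$.

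We differentiate $\mc E''$ using \eqref{W}. No derivative is lost, for three reasons.
\begin{itemize}
\item The transport operator is scalar, and skew-adjoint modulo order $0$. It contributes only commutators.
\item $J\mc H$ has order $1/2$ in $Y$, so it is harmless in the forms of order $-1/2$.
\item In the two displayed forms, $J\mc H$ also contributes only commutators. Indeed $\mc HJ\mc H$ is skew-adjoint, and $J(J\mc H)+(J\mc H)^*J=0$.
\end{itemize}
The term in which $Z'$ replaces $Z$ is negligible by \eqref{Z8}, and so are the terms containing $\ell_\al$. The rest is a form of order $0$ in $Y$, linear in $Z$, with coefficients depending on $u$. By construction, its value at $u=0$ cancels \eqref{cubic} in the present region. Passing from $0$ to $u^\sharp$ costs $t^{-25/24}E_0^2$. Passing from $u^\sharp$ to $u$ costs $E_0E_{ax}$, as in \eqref{swap}. For this last point one first truncates the kernels of $\mathfrak b$ and $\mathfrak b'$ to $|X-X'|\le1$. The discarded parts are smoothing and need no commutation.

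Thus $\frac d{dt}(\mc E_0+\mc E'')$ is negligible. Since $E_{ax}+\|\dot u\|_2\les\de t$, the quantity $f=(\mc E_0+\mc E''+\de^2t^2)^{1/20}$ satisfies $f'\les t^{-25/24}f+(\de t)^{1/10}$. This gives $E_0\les\de t^{11}$. The bound on $Z$ follows from $u^\sharp=\dot u+(u_c-\tilde u)+g$.
\end{proof}

\section{Decay of the radiation}\label{decay}

\begin{prop}\label{disp}
On $[1,T]$ we have $t^{5/12}\|Z\|_{W^{m+1,4}}+t^{25/48}\|Z\|_{W^{m+1,8}}\les\de$.
\end{prop}

For $N\in2^{\mathbb Z}$, let $f_N=P_Nf$ be the Littlewood-Paley piece of $f$. We set
$$\bar N=\min(N,1),\qquad N_*=\bar Nt^{1/3},$$
and use the same notation for other frequencies and for angles. For dyadic $\te\le1$, let $\Sigma_\te$ be a partition of the plane into symmetric double sectors $\Ga$ of aperture $\approx\te$, with smooth projections $P_\Ga$. Interpolation between $L^2$ and $L^\infty$ or $L^1$ gives, for $q\ge2$,
\begin{equation}\label{orth}
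\Big\|\sum_\Ga P_NP_\Ga f_\Ga\Big\|_q\les\big\|\,\|f_\Ga\|_q\big\|_{\ell^{q'}},\qquad
\big\|\,\|P_NP_\Ga f\|_{q'}\big\|_{\ell^q}\les\|f\|_{q'} .
\end{equation}
We define
$$\sn f_N=\big\|\,\|P_\Ga f_N\|_4\big\|_{\ell^{4/3}(\Sigma_{\bar N})},\qquad
\sn f^*_N=\big\|\,\|P_\Ga f_N\|_{4/3}\big\|_{\ell^{4/3}(\Sigma_{\bar N})}.$$
By \eqref{orth}, $\sn f_N$ controls $\|f_N\|_4$, and also the same expression with any coarser partition. Let
$$\vt(x)=\min(x^{5/4},x^{-1/5}),\qquad \vt'(x)=x^{1/2}+x^{11/20}.$$
We denote by $\|Z\|_{\mc X}$ the least $A$ such that, for all $N$ and all $t$ in the interval considered,
\begin{equation}\label{X}
\sn Z_N\le A\jp N^{-m'}t^{-5/12}\vt(N_*),\qquad \|Z_N\|_2\le A\jp N^{-m'}t^{-1/6}\vt'(N_*).
\end{equation}

The radial function $\La$ is increasing, has negative second derivative, and equals $|\xi|-|\xi|^3/6+O(|\xi|^5)$ near $0$. On a sector of $\Sigma_N$ with $N$ small, put $\xi=(N\xi_\parallel,N^2\xi_\perp)$. Up to a linear term, $N^{-3}\La$ becomes $\xi_\perp^2/(2\xi_\parallel)-\xi_\parallel^3/6+O(N^2)$, whose Hessian determinant is close to $-1$. By stationary phase, the kernel of $P_NP_\Ga e^{it\omega}$ is therefore $O(N^3\jp{\bar N^3t}^{-1})$ for $\Ga\in\Sigma_{\bar N}$. In the same way, that of $P_Ne^{it\omega}$ is $O(N^2\jp{\bar Nt}^{-1/2}\jp{\bar N^3t}^{-1/2})$. Up to factors $\jp N^r$, we deduce
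\begin{equation}\label{lin}
\sn{e^{it\omega}f}_N\les\frac{\bar N^{3/2}}{\jp{\bar N^3t}^{1/2}}\sn f_N^*,\qquad
\|e^{it\omega}f_N\|_8\les\jp t^{-3/4}\|f_N\|_{8/7}.
\end{equation}
With the same convention, Bernstein's inequality on each sector and \eqref{orth} give
\begin{equation}\label{bern}
\|f_N\|_2\les\bar N^{3/4}\sn f^*_N,\qquad \sn f^*_N\les\bar N^{-1/4}\|f_N\|_{8/7}.
\end{equation}

\subsection{The linear part}
Let $Z^0(t)=e^{i(t-1)\omega}Z(1)+\int_1^te^{i(t-\tau)\omega}e(D)\mc D\Theta\,d\tau$.

\begin{lem}\label{linear}
We have $\|Z^0\|_{\mc X}\les\de$ and $\|Z^0_N\|_8\les\de\jp N^{-m'}t^{-13/24}$.
\end{lem}
\begin{proof}
Call a source \emph{integrable} if its $W^{m'+r,8/7}$ norm is $\les\de\tau^{-17/16}$. By \eqref{lin} and \eqref{bern}, its Duhamel integral over any time interval satisfies the required bounds. So does the free evolution of $e(D)u^R(1)$. The sources $\mc D\Theta$ and $\mc O_{loc}(\de\tau^{-1})$ are integrable. It remains to treat $\int_1^\infty e^{i(t-\tau)\omega}e(D)S_0\,d\tau$.

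Write $S_\pm(x-\ga)=S_\pm(x)+\p_xf_\pm(x,\ga)$ with $f_\pm$ localized. Since $\omega^2+\xi_2^2\approx|\xi|^2$, we have $\xi_1=m_1\omega+m_2\xi_2$ with Mikhlin multipliers $m_1,m_2$. We integrate by parts in $\tau$; there is no boundary term, as $b(1)=0$. The terms containing $f_\pm$ are replaced by $\p_\tau$ and $\p_y$ of $\p_yb_\pm f_\pm$, which are integrable sources.

For $\p_yb_\pm\,S_\pm(x)$, we set $\Omega=\omega\mp\la_1\xi_2$ and use the identity
\begin{equation}\label{one}
1=\frac{\Omega}{\Omega^2+\xi_2^4}\,\Omega+\frac{\xi_2^2}{\Omega^2+\xi_2^4}\,\xi_2^2 .
\end{equation}
It replaces $b_\pm$ by $(\p_\tau\mp\la_1\p_y)b_\pm$ or $\p_y^2b_\pm$, which are $\mc O(\de\tau^{-1})$ by \eqref{S}. For $N\gtrsim1$ we obtain integrable sources.

Let now $N$ be small. The homogeneous function $c\xi_1\mp\la_1\xi_2-|\xi|$ has simple zeros along two rays, on which $\xi_2\ne0$. Let $\Ga\in\Sigma_N$ lie $j$ sectors away from the nearest of them. On $\Ga$ we have $|\Omega|+\xi_2^2\gtrsim\jp jN^2$. So the two fractions in \eqref{one}, localized by $P_NP_\Ga$, have kernels of $L^1$ norm $\les(\jp jN^2)^{-1}$.

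Cut $b_\pm$ smoothly into pieces $\tau\approx R$, with $R\ge1$ dyadic. A piece has norm $\les\de R$ in $L^1_{\tau,y}$ and $\les\de R^{1/4}$ in $L^2_{\tau,y}$. The operators $\p_\tau\mp\la_1\p_y$ and $\p_y^2$ improve both bounds by $R^{-1}$. Put $\varrho=N^2R$. Using \eqref{one} when it helps, we gain the factor $\kappa_j=\min(1,(\jp j\varrho)^{-1})$. By the kernel bound, Bernstein's inequality and \eqref{trace}, the contribution $I$ of $(N,\Ga,R)$ satisfies
$$\|I\|_\infty\les\de N^2\varrho\,\kappa_j\,\jp{N_*}^{-3}\log(2+N_*),\qquad \|I\|_2\les\de N^{1/2}\min(\varrho,\varrho^{1/4})\,\kappa_j .$$
Interpolate to $L^q$, $q=2,4,8$, and take the $\ell^{q'}$ norm in $j$. The dependence on $R$ becomes $\min(\varrho^{1/q},\varrho^{-3/(2q)})$, which is summable. The total is
$$\les\de N^{2-3/q}\big(\jp{N_*}^{-3}\log(2+N_*)\big)^{1-2/q}.$$
This implies the three required bounds.
\end{proof}

\subsection{The nonlinear problem}
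We have $Z'=\mc Q(Z,Z)+\mc C+e(D)\mc D\Theta$. The term $\mc C$ is $e(D)\mc D$ applied to a quasi-local function of $u^\sharp$ which vanishes to third order. The quadratic term is
$$\mc Q=-\dv(\eta^\sharp\na\psi^\sharp)-\La^2(\eta^\sharp\La^2\psi^\sharp)+\tfrac i2\La\big((\La^2\psi^\sharp)^2-|\na\psi^\sharp|^2\big).$$
It is a sum of bilinear multipliers in $Z,\bar Z$, and we omit the conjugations from the notation. Let $A\in[\de,1]$ be small and such that \eqref{X} holds. We shall prove that $\|Z\|_{\mc X}\les\de+A^2$.

\smallskip\noindent\emph{Step 1. The normal form.} Localize the output of $\mc Q$ at frequency $N$, and the inputs at $N_1$ and $N_2$. Let $L$ and $H$ be the smallest and the largest of the three. Decompose further according to the angle $\approx\te$ between the lines spanned by the lowest frequency and by a highest one. Here $\te\in[\bar H,1]$ is dyadic, and the piece $\te=\bar H$ contains all smaller angles. Call these pieces $\mc Q^\te$. We claim that their phases $\Phi=\La(\xi+\xi')\pm\La(\xi)\pm\La(\xi')$ satisfy
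$$|\Phi|\gtrsim\mu:=\bar L\te^2 .$$
Up to a permutation, a phase whose signs are not all equal has the form $\La(\xi)+\La(\xi')-\La(\xi+\xi')$. For $H\les1$, the claim follows by adding
\begin{align*}
\La(|\xi|)+\La(|\xi'|)-\La(|\xi|+|\xi'|)&\gtrsim|\xi||\xi'|(|\xi|+|\xi'|),\\
\La(|\xi|+|\xi'|)-\La(|\xi+\xi'|)&\gtrsim\min(|\xi|,|\xi'|)\,\angle(\xi,\xi')^2 .
\end{align*}
For $H\gtrsim1$ it follows from the strict concavity of $\La$.

Each $\mc Q^\te$ is a sum over $\Ga\in\Sigma_\te$ of operators whose three frequencies lie in a fixed dilate of $\Ga$. Take as variables the lowest frequency and a highest one. They range over boxes of sizes $L\times L\te$ and $H\times H\te$. For small $\te$, write $\La(\xi)=|\xi_\parallel|+(\La(\xi)-|\xi_\parallel|)$. The contribution of the first terms to $\Phi$ either vanishes identically or dominates. That of the second terms is $L\te^2$ times a smooth function of the rescaled variables. Hence the kernel of each sector piece has $L^1$ norm $\les\bar N\jp H^r$. After division of the symbol by $i\Phi$, the norm is $\les\bar N\jp H^r/\mu$. The same bounds hold for $\te\approx1$, by isotropic rescaling. We denote by $\mc B^\te$ the operator $\mc Q^\te$ divided by $i\Phi$.

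Let $\chi_1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Integration by parts in time gives
\begin{equation}\label{NF}
Z=Z^0+\sum\chi_1(\mu t)\mc B^\te(Z,Z)+\int_1^te^{i(t-\tau)\omega}\big(F_2+F_3+\mc C\big)\,d\tau ,
\end{equation}
where
$$F_2=\sum\big[(1-\chi_1(\mu t))\mc Q^\te-\mu\chi_1'(\mu t)\mc B^\te\big](Z,Z),\qquad
F_3=-\sum\chi_1(\mu t)\big[\mc B^\te(Z',Z)+\mc B^\te(Z,Z')\big].$$
Note that $\mu t=L_*\te_*^2$. In $F_2$ we thus have $H_*\le\te_*\les L_*^{-1/2}$, and so $L_*\les1$. In the other two sums $\te_*\ge\max(H_*,L_*^{-1/2})\geq1$.

A sector of $\Sigma_\te$ meets $O(\te/\bar N)$ sectors of $\Sigma_{\bar N}$. By \eqref{orth} and H\"older's inequality,
\begin{equation}\label{bil}
\sn{\mc Q^\te(f,f')}^*_N+\mu\sn{\mc B^\te(f,f')}_N^*\les\jp H^r(\bar N\te)^{1/2}\|f_{N_1}\|_2\,\sn{f'}_{N_2},
\end{equation}
and the roles of the inputs can be exchanged.

The weights in \eqref{X} make all sums over frequencies $\geq1$ converge. They leave a factor $\jp N^{r-m'}$, which we do not write. With this convention, \eqref{X} and \eqref{Theta} give
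\begin{equation}\label{Zp}
\|Z'_N\|_2\les A^2\bar Nt^{-5/6}\jp{N_*}^{-1/5},\qquad \sn{\mc C}^*_N\les A^2\bar N^{1/2}t^{-5/4}.
\end{equation}

\smallskip\noindent\emph{Step 2. The critical estimate.} We claim that
\begin{equation}\label{crit}
\sn{F_2+F_3+\mc C}^*_N\les A^2t^{-11/12}N_*^{-1/5}=A^2\bar N^{-1/5}t^{-59/60}.
\end{equation}
For $\mc C$ this follows from \eqref{Zp}. By \eqref{bil}, a term of $F_2$ is bounded by $A^2t^{-11/12}$ times
$$(N_*\te_*)^{1/2}\vt'(N_{1*})\vt(N_{2*}).$$
\begin{itemize}
\item Suppose that an input is lowest, say $N_1=L$, so that $N\approx N_2$. The sum in $\te$ is $\les N_*^{1/2}L_*^{1/4}\vt(N_*)$. The sum over $L_*\les N_*^{-2}$ is $\les\vt(N_*)$.
\item Suppose that $N=L$. The sum in $\te$ is $\les N_*^{1/4}(\vt\vt')(H_*)$. The sum over $H_*\les N_*^{-1/2}$ is $\les N_*^{3/40}$, and here $N_*\les1$.
\end{itemize}
Next, a term of $F_3$, with $Z'$ at frequency $N_1$, is bounded by $A^2t^{-11/12}$ times
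$$N_*^{1/2}L_*^{-1}\te_*^{-3/2}N_{1*}\jp{N_{1*}}^{-1/5}\vt(N_{2*}).$$
Summing in $\te$ replaces $\te_*$ by $\max(H_*,L_*^{-1/2})$.
\begin{itemize}
\item If $N_2=L$, we get at most $\jp{N_*}^{-1/5}L_*^{-1}\vt(L_*)$, which is summable in $L$.
\item If $N_1=L$, the sum in $L$ is $\les\jp{N_*}^{-1/2}\vt(N_*)$.
\item If $N=L$, we get at most $N_*^{-1/2}\max(H_*,N_*^{-1/2})^{-3/2}H_*^{3/5}$. The sum in $H$ is $\les\min(N_*^{-1/20},N_*^{-7/5})$.
\end{itemize}
This proves \eqref{crit}. By \eqref{lin} and \eqref{bern}, the integral in \eqref{NF} is then bounded by
$$A^2t^{-5/12}\min(N_*^{13/10},N_*^{-1/5})\ \text{ in }\sn\cdot_N,\qquad A^2t^{-1/6}N_*^{11/20}\ \text{ in }L^2 .$$

For the boundary terms in \eqref{NF}, we put both inputs in $L^4$ and use Bernstein's inequality on the output sectors. The norms $L^2$, $\sn\cdot_N$ and $L^8$ are bounded by
$$A^2t^{-1/6-\kappa}\sum N_*L_*^{-1}\te_*^{-2}(N_*^2\te_*)^\kappa\,\vt(N_{1*})\vt(N_{2*}),$$
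with $\kappa=0$, $\frac14$ and $\frac38$ respectively. We separate the case of a lowest input from the case $N=L$. The sum is then
\begin{equation}\label{bdry}
\les\jp{N_*}^{3\kappa-1}\vt(N_*)+\min(N_*^{1+3\kappa/2},N_*^{3\kappa-2}).
\end{equation}
For the three values of $\kappa$, this is $\les\vt'(N_*)$, $\les\vt(N_*)$ and $\les1$ respectively. Hence \eqref{X} holds for $N\les1$ with the constant $C(\de+A^2)$.

\smallskip\noindent\emph{Step 3. High frequencies.} For $N\gg1$ we have $N_*=t^{1/3}$, and Step 2 loses a factor $N^r$. We show that its conclusions can be improved by $t^{-1/100}$. This is enough for $N^r\le t^{1/100}$. For $N^r\ge t^{1/100}$, Proposition \ref{high} gives \eqref{X} with the constant $C\de$, because $n-m'=s/16$ is large.

The improvement is already contained in \eqref{bdry}, in the bound on $\mc C$, and in the last two cases of $F_3$. In $F_2$, one input has frequency $L\les1/t$. Putting it in $L^4$ and the other input in $L^2$ gives $A^2t^{-5/4+1/60}$.

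In the case $N_2=L$ of $F_3$, we expand $Z'$. The parts coming from $\mc C$ and $\Theta$ are smaller than needed. We are left with the terms
$$\mc B\big(Z_L,\mc Q(Z_{L'},Z_{N'})\big),\qquad L'\le N' .$$
They gain at least $t^{-1/60}$ unless $t^{-1}\les L,L'\ll t^{-1/4}$, in which case $N'\approx N$. We restrict to this range with smooth cut-offs symmetric in $L$ and $L'$. Let $\zeta,\zeta'$ be the low frequencies, $\xi$ the high one, and $\Psi$ the total phase. Symbol bounds now refer to the $L^1$ norm of the kernel, up to powers of $N$. There are three cases.
\begin{itemize}
\item The high-frequency argument of $\mc B$ is conjugated. Then the phase of $\mc B$ is $\gtrsim1$, the symbol is $O(1)$, and the term is $O(A^2t^{-5/4})$ in $L^{4/3}$.
\item Only the high-frequency argument of $\mc Q$ is conjugated. Then $|\Psi|\gtrsim1$.
\item Neither is conjugated. With $\mathfrak q$ the symbol of $\mc Q$, the trilinear symbol is a constant multiple of $\mathfrak q(\zeta,\xi+\zeta')\mathfrak q(\zeta',\xi)/\Phi(\zeta,\xi+\zeta')$. Here $|\Phi(\zeta,\cdot)|\approx L$ and $\Psi=\Phi(\zeta,\xi)+\Phi(\zeta',\xi)+O(LL')$. We replace $\xi+\zeta'$ by $\xi$, and symmetrize in the two low inputs. This gives
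$$\Psi\,\frac{\mathfrak q(\zeta,\xi)\,\mathfrak q(\zeta',\xi)}{2\,\Phi(\zeta,\xi)\,\Phi(\zeta',\xi)} .$$
The errors are $O(L'/L)$ and $O(1)$. Both gain $t^{-1/4}$ over the original bound $O(1/L)$.
\end{itemize}
In the last two cases the symbol is $\Psi\cdot O(1/(LL'))$, and we integrate by parts in time once more. By \eqref{X} and \eqref{Zp},
$$\sum_LL^{-1}(\|Z_L\|_4+\|Z_L\|_\infty)\les At^{-1/12},\qquad \sum_{1/t\les L\le1}L^{-1}\|Z'_L\|_2\les A^2t^{-5/6}\log(2t).$$
So the new boundary terms gain $t^{-1/6}$ over \eqref{X}. The new integrands are $O(A^2t^{-1})$ in $L^{4/3}$, whether the derivative falls on an input or on a cut-off. Since $\frac{59}{60}+\frac1{100}<1$, all these gains survive the Duhamel integral.

We have proved $\|Z\|_{\mc X}\les\de+A^2$ on every subinterval $[1,T']$. The norm $\|Z-Z^0\|_{\mc X}$ vanishes for $T'=1$, and is finite and continuous in $T'$. Indeed, high frequencies are controlled by Proposition \ref{high}. At low frequencies $\|(Z-Z^0)_N\|_2\le C_TN^2$, because the nonlinearity is a derivative of an $L^1$ function. A continuity argument gives $\|Z\|_{\mc X}\les\de$.

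\smallskip\noindent\emph{Step 4. The $L^8$ norm.} Here logarithms and $r$ derivatives may be lost. The frequencies $N\le1/t$ are handled by \eqref{X} and Bernstein's inequality. The boundary terms are handled by \eqref{bdry}. Interpolation in \eqref{X} bounds $Z_N$ in $L^{8/3}$, with $\ell^2$ summation over sectors, by
$$\de t^{-7/24}\min(N_*^{7/8},N_*^{7/40}).$$
Since $\frac7{40}<\frac15$, this and \eqref{Theta} give $\|Z'_N\|_{8/5}\les\de^2\bar Nt^{-17/24}$.

We estimate $F_2$ in $L^{8/7}$, with the lower input in $L^{8/3}$ and the other in $L^2$. Each term is at most $\de^2t^{-19/24}$ times one of the following bounded factors:
$$N_*L_*^{7/8}\vt'(N_*)\ \text{ with }L_*\les\min(N_*,N_*^{-2}),\qquad\quad N_*H_*^{29/40}\ \text{ with }H_*\les N_*^{-1/2},\ N_*\les 1.$$
We estimate $F_3$ in $L^{8/7}$, with $Z'$ in $L^{8/5}$ and $Z$ in $L^4$. Each term is at most $\de^2t^{-19/24}$ times $N_*L_*^{-1}\te_*^{-2}N_{1*}\vt(N_{2*})\les1$. In both cases the sectors are summed by \eqref{orth} and H\"older's inequality. Finally $\|\mc C_N\|_{8/7}\les\de^2t^{-5/6}$.

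By \eqref{lin} and Lemma \ref{linear}, $\|Z\|_{W^{m+1,8}}\les\de t^{-13/24}\log^C(2t)$. Together with \eqref{X}, this proves Proposition \ref{disp}. \qed

\section{End of the proof of Theorem \ref{main}}\label{end}

As long as \eqref{B1} and \eqref{B2} hold, $1+\eta$ and $\mathfrak a$ are close to $1$. Proposition \ref{weighted} and Lemma \ref{quasi} bound the norms of the local theory on bounded time intervals; the potential itself is recovered by integrating its equation in time. They also show that $U-Q_c$ stays exponentially localized. Hence $U$ and $h$ can be continued, and the norms in \eqref{B1} and \eqref{B2} are continuous in time.

These norms are $O(\de)$ initially. By Proposition \ref{modul}, Proposition \ref{disp} and \eqref{gq}, they remain $O(\de)$, which is less than $\de_1/2$ for $\de$ small. The solution is therefore global, and the bounds hold for all times. Finally,
$$u-u_c(x-\ga)=u^R+(u^b-u_c)(x-\ga).$$
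The first term is $O(\de t^{-25/48})$ in $W^{m-1,\infty}$, and the second is $O(\de t^{-1/2})$. The bounds on $\ga$ follow from \eqref{mod} and from $\|\ga\|_\infty\le\|p\|_1$. \qed

\section{Appendix: Proof of Lemma \ref{DN}}

Flatten the fluid domain onto $\R^2\times(-1,0)$ by the map $(X,z)\mapsto(X,z+(1+z)\eta)$. The Laplace equation becomes $\dv_{X,z}(P\na_{X,z}\phi)=0$, where
$$P=\begin{pmatrix}(1+\eta)I&-(1+z)\na\eta\\-(1+z)\na\eta^t&\dfrac{1+(1+z)^2|\na\eta|^2}{1+\eta}\end{pmatrix}.$$
Let $\mc P$ be the orthogonal projection in $L^2$ onto the gradients of functions vanishing at $z=0$. Let $J_0v=(v,0)$ be the extension which is constant in $z$, and let $J_1\psi=\na_{X,z}e^{z\jp D}\psi$. The variational formulation gives
$$K[\eta]=J_0^*\,\mc K\,J_0,\qquad G[\eta]=J_1^*\,\mc K\,J_1,\qquad \mc K=P-P\big(1+\mc P(P-1)\big)^{-1}\mc PP .$$
For the second formula, note that $\mc K$ is symmetric and annihilates the range of $\mc P$. That range contains $J_1\psi-J_0\na\psi$.

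We regard $\mc P$, $J_0$ and $J_1$ as Fourier multipliers in $X$, with values in operators into $L^2(-1,0)^3$. They are symbols of orders $0$, $0$ and $1/2$. For $\mc P$ this follows from the inequality $\jp\xi\|f\|\les\|(i\xi f,\p_zf)\|$, valid when $f(0)=0$. These symbols extend holomorphically to $|\operatorname{Im}\xi|\le3/4$, so their kernels decay exponentially off the diagonal. Their conjugates by the weights in \eqref{family} are therefore pseudodifferential of the same orders.

The weights commute with $P$. For $\eta$ small in $W^{r,\infty}$, a Neumann series inverts the conjugate of $1+\mc P(P-1)$ on any given finite range of spaces $H^\mu_XL^2_z$. A derivative in $\eta$ inserts a multiplication by a derivative of $P$, and the weight of its argument can be moved through the product. The iterated commutators of \eqref{family} with $\p_j$ and $X_j$ are finite sums of products of the same kind. Each commutator with $X_j$ lowers the order by one. Beals' characterization \cite{Bea} now gives the bounds on the symbols. Replacing $\na$ by $\na^p$ only changes $P$ and $J_0$ by smooth functions of $p$, so the same proof applies. \qed

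\end{document}
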